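\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\vs}{\vspace{5pt}}
\newcommand{\n}{\noindent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\we}{\wedge}
\newcommand{\ol}{\overline}
\newcommand{\dbar}{\overline\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\scal}{scal}

\newtheorem{theorem}{Theorem}
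\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{exa}{Example}
\newcommand{\bproof}{\n{\it Proof: }}
\newcommand{\eproof}{\quad QED\vs}

\begin{document}

\title{Almost Flat Hermitian Manifolds\\ and Invariant Complex Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\n{\bf Abstract.} We prove a complex counterpart of the Gromov--Ruh
theorem. A compact Hermitian manifold whose sectional curvature is small
relative to its diameter, in terms of the dimension alone, is biholomorphic to
an infra-nilmanifold with an invariant complex structure if and only if its
Kodaira dimension is non-negative. No bound on the derivatives of the complex
structure is assumed. If such a bound is given, the curvature condition can be
relaxed to a lower Ricci bound on an aspherical manifold. Up to finite covers,
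these conditions characterize complex nilmanifolds.\vs

\n AMS Subject Classification: 53C55; 32G05, 53C20, 22E25\par}

\section{Introduction}

This paper is concerned with recognizing invariant complex structures. A
\emph{complex nilmanifold} is a compact quotient $\Ga\bs G$ of a simply
connected nilpotent Lie group by a lattice, equipped with a left-invariant
complex structure. Its quotients by free holomorphic actions of finite groups
are the \emph{complex infra-nilmanifolds}.

McLaughlin, Pedersen, Poon and Salamon \cite{MPPS} raised the question of how
far the invariant structures account for all complex structures on a
nilmanifold. They proved that small deformations of an abelian complex structure
on a 2-step nilmanifold remain invariant. The 2-step hypothesis was removed in
\cite{CFP}. Rollenske \cite{Rol1} reduced the general case to a conjecture on
Dolbeault cohomology, which has now been proved by Hasegawa, Sillari and
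Tomassini \cite{HST}. Deformations in the large are treated for tori and various
other nilmanifolds in \cite{Cat,Rol2}. All these results concern structures that
are known in advance to be deformations of an invariant one.

Without that knowledge, invariance can fail. The examples of Blanchard and
Sommese \cite{Bla,Som} are diffeomorphic to $T^6$ but are not complex tori. They
have Kodaira dimension $\kappa=-\infty$, and Catanese \cite{Cat} asked whether
such examples exist with trivial canonical bundle. They do not exist among
threefolds with a non-constant meromorphic function \cite{COP}.

In Riemannian geometry, the corresponding recognition problem has a classical
solution. Call a metric \emph{$\eps$-flat} if $|\sec|\cdot\diam^2\le\eps$. By
the theorem of Gromov and Ruh \cite{Gro,Ruh}, a closed $\eps$-flat manifold is
diffeomorphic to an infra-nilmanifold once $\eps$ is small in terms of the
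dimension. Our main result, proved in \S5.3, determines when the same is true
holomorphically.

\vs\n{\bf Theorem}\quad{\it For each $n$ there exists $\eps(n)>0$ with the
following property. A compact complex $n$-manifold $X$ admitting an
$\eps(n)$-flat Hermitian metric is biholomorphic to a complex infra-nilmanifold
if and only if $\kappa(X)\ge0$.}\vs

The curvature is that of the Levi-Civita connection $\na$, so the metric
hypothesis asks nothing of the complex structure $J$ except that it be
orthogonal. There is no reference structure to which $J$ is assumed close, and
no bound on $\na J$. The constant is independent of the group, of the lattice,
and of the multiple of the canonical bundle $K_X$ that has a section. Every
nilmanifold with an abelian complex structure satisfies the hypothesis, and
every complex nilmanifold finitely covers one that satisfies it. We thus obtain
a geometrical characterization of complex nilmanifolds up to commensurability.

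The closest earlier results deal with metrics that are exactly flat. Orthogonal
complex structures on flat tori were studied in \cite{BSV}, and classified on
$T^6$ by Khan, Yang and Zheng \cite{KYZ}. Wang, Yau and Zheng \cite{WYZ} treat
all dimensions, and show in particular that a compact flat Hermitian manifold
with $\kappa=0$ is finitely covered by a complex torus. In the flat case $J$ is
a holomorphic map to $SO(2n)/U(n)$. This description is lost as soon as there is
any curvature, and a non-abelian nilmanifold has no flat metric.

Our second result, proved in \S5.1, dispenses with the sectional curvature bound
at the price of an arbitrary fixed bound on $\na J$. It is a holomorphic
counterpart of the rigidity theorems for almost non-negative Ricci curvature in
\cite{Col,KW}.

\vs\n{\bf Theorem}\quad{\it For each $n$ and $\Lambda$ there exists $\eps>0$
with the following property. A compact aspherical Hermitian $n$-manifold $X$
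with $\Ric\cdot\diam^2\ge-\eps$ and $|\na J|\cdot\diam\le\Lambda$ is
biholomorphic to a complex infra-nilmanifold if and only if $K_X$ is
pseudo-effective.}\vs

The proofs have two parts. In \S\S3--4 we assume that $\na J$ is bounded and
small in $L^2$. We regard the inclusion of the fundamental group in its Malcev
completion as a flat connection, and put the $(0,1)$ part of this connection in
Coulomb gauge under the complexified group. We prove that it then takes values
in a subalgebra of exactly half the dimension. This subalgebra is the required
invariant structure, and the developing map gives the biholomorphism. The
preliminary construction of a real Maurer--Cartan coframe is in the spirit of
\cite{Ruh,ACGR}, and the use of almost parallel forms goes back to
\cite{Gal,Col}.

In \S5 we show that the hypothesis on $K_X$ forces $\na J$ to be small. For the
first theorem, the point is that a root of a pluricanonical form is a
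multivalued harmonic form for \emph{every} Hermitian metric. We control it at
all scales by means of Almgren's frequency function \cite{Alm,GL}, which was
applied to two-valued harmonic forms by Taubes \cite{Tau}.

The final section gives applications. We do not settle Catanese's question in
general, but we show that no example of the kind he asked for, in any dimension,
has an $\eps(n)$-flat Hermitian metric.

\section{Invariant complex structures}

All manifolds are connected. Our results are elementary for curves, and we
assume that the complex dimension $n$ is at least 2.

Let $G$ be a simply connected nilpotent Lie group of dimension $2n$, with Lie
algebra $\g$ and complexification $G_\bC$. An invariant complex structure $J$ is
the same thing as a complex subalgebra $\fq=\g^{0,1}$ satisfying
\begin{equation}\label{split}\g_\bC=\fq\oplus\ol\fq.\end{equation}
It is \emph{abelian} if $[\fq,\fq]=0$. Put $Q=\exp\fq$. We quote the following
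from \cite[Theorem 1.2]{HRSTW}, in the form given in \cite[\S3.1]{HST}.

\begin{lemma}\label{snow} The natural map $(G,J)\to G_\bC/Q$ is a
biholomorphism. Moreover, there is a biholomorphism $(G,J)\to\bC^n$ which,
together with its inverse, is polynomial in real exponential coordinates.
\end{lemma}

Let $X$ be the quotient of a complex nilmanifold $\Ga\bs G$ by a finite group
acting freely and holomorphically. Its deck transformations on $G$ are then
affine, so that our terminology agrees with the usual one. Indeed, a deck
transformation $\varphi$ normalizes $\Ga$, and the induced automorphism of $\Ga$
extends to an automorphism $\sigma$ of $G$ \cite{Mal}. The map
$b(x)=\sigma(x)^{-1}\varphi(x)$ is $\Ga$-invariant, hence bounded. Thus
$\varphi$ has polynomial growth, and is polynomial by Lemma~\ref{snow} and
Liouville's theorem. It follows that $b$ is a bounded polynomial map, and so is
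constant.

Invariant $(n,0)$-forms on a complex nilmanifold are closed
\cite[Theorem 2.7]{BDV}. A complex infra-nilmanifold therefore has torsion
canonical bundle. This proves the `only if' part of both theorems of the
Introduction.

We shall also need the following well-known fact.

\begin{lemma}\label{iso} A holomorphic homotopy equivalence $f\colon X\to M$
between compact complex $n$-manifolds is a biholomorphism.\end{lemma}

\bproof The map has degree one, so it is a modification. There is thus an
analytic set $S\subset M$ of codimension at least 2, outside which $f$ is an
isomorphism, such that $D=f^{-1}(S)$ is the zero set of the Jacobian. The map
$H^*(M,S)\to H^*(X,D)$ is an isomorphism, and so is $H^*(S)\to H^*(D)$ by the
five lemma. Hence $H^{2n-2}(D,\R)=0$, and the hypersurface $D$ is empty.\eproof

\subsection{Almost flat metrics}

For an invariant Hermitian structure, $\na J$ is linear and the curvature is
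quadratic in the structure constants of a unitary frame. There are two ways of
making these tensors small relative to the diameter.

\begin{exa}\label{nilp} Suppose that $J$ is \emph{nilpotent} in the sense of
\cite{CFGU}, as is every abelian complex structure. This means that there is a
basis $\om^1,\dots,\om^n$ of invariant $(1,0)$-forms such that $d\om^k$ involves
only the $\om^i$ and $\ol\om^i$ with $i<k$. Declare the forms $t^{3^k}\om^k$ to
be unitary. As $t\to0$, the structure constants and the diameter of $\Ga\bs G$
tend to zero. Hence so do $|\sec|\cdot\diam^2$ and $|\na J|\cdot\diam$.\end{exa}

\begin{exa}\label{dense} Let $J$ be any invariant complex structure, and fix an
invariant Hermitian metric. Choose a strong Malcev basis $Y_1,\dots,Y_{2n}$ for
$\Ga$. The elements $\exp(Y_i/m)$ generate a lattice $\Ga_m$ containing $\Ga$
with finite index. Every $\Ga_m$-orbit contains a point
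$\exp(t_1Y_1)\cdots\exp(t_{2n}Y_{2n})$ with $0\le t_i<1/m$, so the diameter of
$\Ga_m\bs G$ tends to zero. Thus, for every $\eps>0$, each complex nilmanifold
finitely covers one with an $\eps$-flat Hermitian metric.\end{exa}

\section{Harmonic theory}

Let $(X,J,g)$ be a compact Hermitian manifold with fundamental form $\om$, and
put $\tau=|\na J|$. Since $J$ is integrable, $\tau$ and $|d\om|$ are comparable,
with constants depending only on $n$. Integrals over $X$ and $L^p$ norms are
taken with respect to the Riemannian measure normalized to have total mass one.

We shall argue by contradiction, so throughout \S\S3--4 we consider a
\emph{sequence} of compact Hermitian $n$-manifolds satisfying
\begin{equation}\label{hyp}
\diam=1,\qquad\Ric\ge-o(1),\qquad\|\tau\|_\infty\le C,\qquad\|\tau\|_2=o(1).
\end{equation}
The index is suppressed, and all assertions are understood to hold for
sufficiently large values of it. The letter $C$ denotes constants independent of
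the index, and $o(1)$ denotes numbers tending to zero. The volume is allowed to
collapse.

Put $\nu=n/(n-1)$. The bounds on the diameter and Ricci curvature give uniform
Sobolev and Poincar\'e inequalities \cite{Gal}:
\begin{equation}\label{sob}
\|f\|_{2\nu}\le C(\|df\|_2+\|f\|_2),\qquad
\|f-\textstyle\int f\|_p\le C\|df\|_p\quad(p=1,2).
\end{equation}
By (\ref{hyp}) we have $\|\tau\|_{2n}=o(1)$. The inequalities of H\"older and
Kato then show that any tensor $a$ satisfies
\begin{equation}\label{tors}
\|\tau a\|_2\le\|\tau\|_{2n}\|a\|_{2\nu}\le o(1)(\|\na a\|_2+\|a\|_2).
\end{equation}

\subsection{Bochner formulae}

Let $P$ denote any one of the three operators
\[(d,d^*)\ \text{on 1-forms},\qquad\sqrt2\,(\dbar,d^*)\ \text{on
$(0,1)$-forms},\qquad\sqrt2\,\dbar\ \text{on functions}.\]
Note that $d^*=\dbar^*$ on $(0,1)$-forms. It is important that the next formula
involves no derivative of $\na J$, and no curvature other than the Ricci tensor.

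\begin{lemma}\label{boch} For smooth $a,b$ in the domain of $P$,
\[\int\la\na a,\na b\ra+\int\Ric(a,b)=\int\la Pa,Pb\ra+\mathcal E,\qquad
|\mathcal E|\le C\!\int\tau\big(|a||\na b|+|\na a||b|\big).\]
The Ricci term is extended as a Hermitian form, and is absent for functions.
\end{lemma}

\bproof For $(d,d^*)$ this is Bochner's formula, with $\mathcal E=0$. If $a,b$
are $(0,1)$-forms, the Hodge--Riemann relations give the pointwise identity
\[da\we d\ol b\we\frac{\om^{n-2}}{(n-2)!}=\Big(\la\dbar a,\dbar b\ra-
\la\partial a,\partial b\ra+\la da,\om\ra\ol{\la db,\om\ra}\Big)
\frac{\om^n}{n!}.\]
By Stokes' theorem, the integral of the left-hand side is an error of the
permitted kind. Also $\la da,\om\ra=\pm i\,d^*a+O(\tau|a|)$, with a universal
sign. Up to permitted errors, therefore,
\[\int\la\partial a,\partial b\ra=\int\la\dbar a,\dbar b\ra+
\int\la d^*a,d^*b\ra,\]
and we substitute this in Bochner's formula. For functions, apply Stokes'
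theorem in the same way to
\[i\,da\we d\ol b\we\frac{\om^{n-1}}{(n-1)!}=\big(\la\partial a,\partial b\ra-
\la\dbar a,\dbar b\ra\big)\frac{\om^n}{n!}.\]
This gives the remaining case.\eproof

\begin{lemma}\label{est} For smooth $a$ in the domain of $P$,
\begin{gather}
\|\na a\|_2\le C\|Pa\|_2+o(1)\|a\|_2,\label{L2}\\
\|a\|_\infty\le C(\|Pa\|_\infty+\|a\|_2).\label{Linf}
\end{gather}\end{lemma}

\bproof For (\ref{L2}), take $b=a$ in Lemma~\ref{boch} and use (\ref{tors}).

The estimate (\ref{Linf}) follows by Moser iteration. Assume that
$\|Pa\|_\infty+\|a\|_2=1$, put $w=(1+|a|^2)^{1/2}$, and take $b=w^{2k}a$ with
$k\ge0$. Then $|dw|\le|\na a|$, and
\[\re\la\na a,\na b\ra=w^{2k}\big(|\na a|^2+2k|dw|^2\big),\qquad
|Pb|+|\na b|\le C(k+1)w^{2k}|\na a|.\]
Since $\tau$ is bounded, Lemma~\ref{boch} gives
\[\int w^{2k}|\na a|^2\le C(k+1)\int w^{2k+1}|\na a|+C\int w^{2k+2}.\]
Hence $\|d(w^{k+1})\|_2\le C(k+1)^2\|w^{k+1}\|_2$. By (\ref{sob}), the same
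bound holds for $\|w^{k+1}\|_{2\nu}$. Taking $k+1=1,\nu,\nu^2,\dots$ in turn, we
obtain $\|w\|_\infty\le C\|w\|_2\le C$.\eproof

\subsection{Almost parallel forms}

\begin{definition} A sequence of tensors $a$ is \emph{almost parallel} if
$\|a\|_\infty\le C$ and $\|\na a\|_2=o(1)$. An \emph{almost parallel system} is
a family $a^1,\dots,a^k$ of almost parallel 1-forms such that
$\int\la a^i,a^j\ra=\delta_{ij}+o(1)$.\end{definition}

The tensor $J$ is almost parallel, and the property is preserved by tensor
products and contractions. By (\ref{sob}), an almost parallel function differs
from its mean by $o(1)$ in $L^2$. An almost parallel system is therefore
\emph{pointwise} orthonormal up to $o(1)$, outside a set of measure $o(1)$. In
particular, the forms $a^i\we a^j$ with $i<j$ have $L^2$ Gram matrix $I+o(1)$.

\begin{lemma}\label{wedge} Let $a^1,\dots,a^k$ be an almost parallel system.
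Suppose that a 1-form $b$ and a 2-form $\rho$ satisfy
\[db=\sum_{i<j}c_{ij}\,a^i\we a^j+\rho\]
with constant $c_{ij}$. Then $|c_{ij}|\le o(1)\|b\|_2+C\|\rho\|_2$. If $b$ and
the $a^i$ have type $(0,1)$, the same holds with $\dbar b$ in place of $db$.
\end{lemma}

\bproof Take the $L^2$ inner product of the equation with $a^l\we a^m$. In
either case the left-hand side gives $\int\la b,d^*(a^l\we a^m)\ra$, which is
bounded by $o(1)\|b\|_2$. Now invert the Gram matrix.\eproof

\begin{lemma}\label{gap} Let $\al^1,\dots,\al^n$ be an almost parallel system of
$(0,1)$-forms. Then $\|b\|_2\le C\|\na b\|_2$ for every $(0,1)$-form $b$ that is
$L^2$-orthogonal to all the $\al^j$.\end{lemma}

\bproof If not, then along a subsequence there are such forms with $\|b\|_2=1$
and $\|\na b\|_2=o(1)$. The functions $\la b,\al^j\ra$ have mean zero, and their
differentials tend to zero in $L^1$. By (\ref{sob}), the functions themselves
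tend to zero in $L^1$. Outside a set of measure $o(1)$, the $\al^j$ form a
nearly unitary frame for the $(0,1)$-forms, so $|b|\to0$ in measure. But $b$ is
bounded in $L^{2\nu}$, whence $\|b\|_2\to0$, a contradiction.\eproof

\section{Deformation of the Maurer--Cartan form}

In addition to (\ref{hyp}), suppose for now that each $X$ comes with a smooth
homotopy equivalence $f\colon X\to M=\Ga\bs G$ to a nilmanifold, necessarily of
dimension $2n$. The group $G$ may vary along the sequence, and it is not assumed
to admit any invariant complex structure.

Let $\tilde f\colon\tilde X\to G$ be a $\Ga$-equivariant lift of $f$, and let
$\theta$ be the pull-back of the left-invariant Maurer--Cartan form. This is a
$\g$-valued 1-form on $X$ with $d\theta+\frac12[\theta,\theta]=0$. Choose a
basis $x^1,\dots,x^{2n}$ of $\g^*$ that is \emph{triangular}, in the sense that
$dx^k=\sum_{i<j<k}c^k_{ij}\,x^i\we x^j$. The components $\theta^k=x^k(\theta)$
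then satisfy
\begin{equation}\label{MC}
d\theta^k=\sum_{i<j<k}c^k_{ij}\,\theta^i\we\theta^j.
\end{equation}

Given a smooth map $\xi\colon X\to\g_\bC$, the map
$\tilde f\exp\xi\colon\tilde X\to G_\bC$ is again equivariant. It pulls the
holomorphic Maurer--Cartan form of $G_\bC$ back to
\begin{equation}\label{gauge}
\theta_\xi=\theta+d\xi+R,\qquad
R=\sum_{l\ge1}(-\ad\xi)^l\Big(\frac\theta{l!}+\frac{d\xi}{(l+1)!}\Big),
\end{equation}
which also satisfies (\ref{MC}). The sum has fewer than $2n$ non-zero terms, and
the component $R^k$ involves only those $\xi^i$ and $\theta^i$ with $i<k$. A
gauge can therefore be fixed by solving linear equations, one component at a
time.

\subsection{The real gauge}

\begin{proposition}\label{real} After a homotopy of $f$ and a change of
triangular basis, $\theta^1,\dots,\theta^{2n}$ is an almost parallel system and
all the $c^k_{ij}$ are $o(1)$.\end{proposition}

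\bproof Solve the equations $d^*d\xi^k=-d^*(\theta^k+R^k)$ successively for real
functions $\xi^k$. Replacing $\tilde f$ by $\tilde f\exp\xi$, we may assume that
$d^*\theta=0$.

We now apply the Gram--Schmidt process, which preserves triangularity. Suppose
that $\theta^1,\dots,\theta^{k-1}$ are almost parallel and $L^2$-orthonormal.
Subtract a combination of $x^1,\dots,x^{k-1}$ from $x^k$, so as to make
$\theta^k$ orthogonal to them.

If $\theta^k$ were zero, Lemma~\ref{wedge} and (\ref{MC}) would give $dx^k=0$.
Then $x^k$ would be a closed 1-form without zeros on $M$, and would define a
non-zero class in the kernel of $f^*$. This is impossible, so we may rescale
$x^k$ to get $\|\theta^k\|_2=1$. Lemma~\ref{wedge} now shows that
$c^k_{ij}=o(1)$. Hence $\|d\theta^k\|_\infty=o(1)$, and $\theta^k$ is almost
parallel by Lemma~\ref{est}.\eproof

From now on we use this basis to identify $\g$ with Euclidean space $\R^{2n}$,
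and $\g_\bC$ with $\bC^{2n}$. The Lie bracket then has norm $o(1)$.

\subsection{The complex gauge}

\begin{proposition}\label{cx} There is a smooth map $\xi\colon X\to\g_\bC$ for
which $A=(\theta_\xi)^{0,1}$ is almost parallel, and
\[d^*A=0,\qquad\dbar A+\tfrac12[A,A]=0,\qquad\|A-\theta^{0,1}\|_2=o(1).\]
\end{proposition}

\bproof The second equation is the $(0,2)$ part of the Maurer--Cartan equation,
and holds for every $\xi$ because $J$ is integrable.

Suppose that $\xi^i$ has been chosen for $i<k$, with $\xi^i$, $\dbar\xi^i$ and
$A^i$ uniformly bounded. We have
\[A^k=(\theta^k)^{0,1}+\dbar\xi^k+(R^k)^{0,1}.\]
The last term involves derivatives of the $\xi^i$ only through $\dbar\xi^i$, and
each of its summands contains a Lie bracket. It is therefore uniformly $o(1)$.

By Hodge theory, there is a smooth function $\xi^k$ of mean zero for which
$d^*A^k=0$. Since $A^k$ is then orthogonal to $\dbar\xi^k$, and
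$(\theta^k)^{0,1}$ is almost parallel,
\begin{align*}
\|\dbar\xi^k\|_2^2&=-\int\la d^*(\theta^k)^{0,1},\xi^k\ra-
\int\la(R^k)^{0,1},\dbar\xi^k\ra\\
&\le o(1)\big(\|\xi^k\|_2+\|\dbar\xi^k\|_2\big).
\end{align*}
By (\ref{sob}) and (\ref{L2}), $\|\xi^k\|_2\le C\|\dbar\xi^k\|_2$. Both these
norms are therefore $o(1)$, and so is $\|A^k-(\theta^k)^{0,1}\|_2$.

Next, $\dbar A^k=\sum_{i<j<k}c^k_{ij}A^i\we A^j$ is uniformly $o(1)$, so $A^k$
is almost parallel by Lemma~\ref{est}. In particular $A^k$ is uniformly bounded.
Hence so is $\dbar\xi^k$, and so is $\xi^k$ by (\ref{Linf}). This completes the
induction.\eproof

The form $A$ has $2n$ components, but at each point there are only $n$
independent $(0,1)$-forms. We thus expect $n$ approximate linear relations with
constant coefficients. The key step is that these relations are exact.

\begin{proposition}\label{sub} The form $A$ takes values in a complex subalgebra
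$\fq$ of $\g_\bC$ satisfying (\ref{split}).\end{proposition}

\bproof Consider the Hermitian matrix $H=(\int\la A^i,A^j\ra)$ as an
endomorphism of $\g_\bC$. Up to $o(1)$, it is the mean of the almost parallel
matrix of functions $\la(\theta^i)^{0,1},(\theta^j)^{0,1}\ra$. Choose a point at
which these functions are within $o(1)$ of their means, and at which the
$\theta^i$ are orthonormal up to $o(1)$. In an orthonormal real coframe, the
projection onto $(0,1)$-forms is represented by a Hermitian projection matrix
$p$ of rank $n$ with $p+\ol p=I$. Hence $H=p+o(1)$ for such a matrix $p$.

It follows that $H$ has $n$ eigenvalues $1+o(1)$ and $n$ eigenvalues $o(1)$. Let
$\fq$ be the sum of the eigenspaces of the first kind. It is within $o(1)$ of
the image of $p$, which is orthogonal to its conjugate. This proves
(\ref{split}).

Choose unitary bases $U_1,\dots,U_n$ of $\fq$ and $V_1,\dots,V_n$ of $\fq^\perp$
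consisting of eigenvectors of $H$, and write
\[A=\sum_j\al^jU_j+B,\qquad B=\sum_j\be^jV_j.\]
Then $\al^1,\dots,\al^n$ is an almost parallel system, and each $\be^j$ is
$L^2$-orthogonal to it. Since $d^*B=0$, Lemma~\ref{gap} and (\ref{L2}) give
\begin{equation}\label{coer}\|B\|_2\le C\|\dbar B\|_2.\end{equation}

Let $N_{lm}$ be the component of $[U_l,U_m]$ in $\fq^\perp$. The component in
$\fq^\perp$ of the equation $\dbar A+\frac12[A,A]=0$ reads
\begin{equation}\label{B}
\dbar B=-\sum_{l<m}\al^l\we\al^m\,N_{lm}+\rho,
\end{equation}
where $\rho$ consists of the brackets with at least one factor $B$. As $A$ is
bounded and the Lie bracket has norm $o(1)$, we have $|\rho|\le o(1)|B|$
pointwise. Lemma~\ref{wedge}, applied to each component of (\ref{B}), yields
\[|N_{lm}|\le o(1)\|B\|_2.\]
Substituting this in (\ref{B}) gives $\|\dbar B\|_2\le o(1)\|B\|_2$. By
(\ref{coer}), $B=0$ once the index is large enough. Then $N_{lm}=0$ as well,
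which says that $\fq$ is a subalgebra.\eproof

\subsection{The developing map}

\begin{proposition}\label{dev} There is an invariant complex structure on $M$
for which $f$ is homotopic to a biholomorphism.\end{proposition}

\bproof Give $G$ the invariant complex structure with $\g^{0,1}=\fq$, and put
$F=\tilde f\exp\xi$. Let $\psi$ be a local holomorphic function on $G_\bC/Q$,
regarded as a function on $G_\bC$. Its differential is obtained by composing the
Maurer--Cartan form with a function $\lambda$ taking values in the annihilator
of $\fq$. Thus
\[\dbar(\psi\circ F)=(\lambda\circ F)(A)=0,\]
and $F$ induces a $\Ga$-equivariant holomorphic map $\tilde X\to G_\bC/Q$. By
Lemma~\ref{snow}, this descends to a holomorphic map $X\to M$. The latter
induces the same isomorphism of fundamental groups as $f$, and is homotopic to
$f$ because $M$ is aspherical. Now apply Lemma~\ref{iso}.\eproof

To pass to arbitrary aspherical manifolds, we use the following theorem of
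Kapovitch and Wilking \cite{KW}. In each dimension there are positive constants
$\eps_0$ and $w$ such that the fundamental group of a closed manifold with
$\Ric\cdot\diam^2\ge-\eps_0$ has a nilpotent subgroup of index at most $w$.

\begin{theorem}\label{core} For each $n$ and $\Lambda$ there exists $\eps>0$
with the following property. Let $X$ be a compact aspherical Hermitian
$n$-manifold of diameter 1 such that
\[\Ric\ge-\eps,\qquad\|\na J\|_\infty\le\Lambda,\qquad\|\na J\|_2\le\eps.\]
Then $X$ is a complex infra-nilmanifold. If $\pi_1(X)$ is nilpotent, then $X$ is
a complex nilmanifold.\end{theorem}

\bproof Otherwise there is a sequence of counterexamples satisfying (\ref{hyp}).
For large index, $\pi_1(X)$ has a normal nilpotent subgroup $\Ga$ of index at
most $w!$, which we take to be the whole group if that is nilpotent. The
corresponding cover $X'$ has diameter between 1 and $2\cdot w!$, and so
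satisfies (\ref{hyp}) after rescaling.

Since $X'$ is a closed aspherical manifold, $\Ga$ is finitely generated and
torsion-free. It is therefore a lattice in a simply connected nilpotent group
$G$ \cite{Mal}, and $X'$ is homotopy equivalent to $\Ga\bs G$. By
Proposition~\ref{dev}, $X'$ is a complex nilmanifold for large index. This is a
contradiction.\eproof

\section{The canonical bundle}

It remains to deduce the smallness of $\na J$ from properties of $K_X$. When
$\na J$ is known to be bounded, an integral formula is enough, and we treat this
case first.

\subsection{Pseudo-effectivity}

Recall that $K_X$ is \emph{pseudo-effective} if it has a singular Hermitian
metric whose curvature current is semi-positive. This holds whenever
$\kappa(X)\ge0$.

We use two results of Gauduchon \cite{Gau}. Let $\eta$ be the Lee form, defined
by $d\om^{n-1}=\eta\we\om^{n-1}$. First, the Chern scalar curvature, normalized
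to agree with the Riemannian one for K\"ahler metrics, is
\begin{equation}\label{chern}\scal^C=\scal+\tfrac12|d\om|^2-d^*\eta.
\end{equation}
Second, there is a smooth function $\phi>0$ with $\int\phi=1$ and
$\partial\dbar(\phi\,\om^{n-1})=0$. This equation is equivalent to
\begin{equation}\label{gaud}d^*(d\phi+\phi\,\eta)=0.\end{equation}

\begin{theorem}\label{ricci} For each $n$ and $\Lambda$ there exists $\eps>0$
such that the conclusions of Theorem~\ref{core} hold for every compact
aspherical Hermitian $n$-manifold with pseudo-effective canonical bundle and
\[\Ric\cdot\diam^2\ge-\eps,\qquad|\na J|\cdot\diam\le\Lambda.\]\end{theorem}

\bproof Consider a sequence of such manifolds, of diameter 1, with $\eps\to0$.
The integral $\int\phi\scal^C$ is a negative multiple of the pairing of the
curvature of $K_X$ with $\phi\,\om^{n-1}$. This pairing is independent of the
metric on $K_X$, singular or not, so $\int\phi\scal^C\le0$. Multiplying
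(\ref{gaud}) by $\log\phi$ and integrating gives
$-\int\phi\,d^*\eta=4\int|d\sqrt\phi|^2$. By (\ref{chern}), therefore,
\[\tfrac12\int\phi\,|d\om|^2+4\int|d\sqrt\phi|^2\le-\int\phi\scal\le2n\eps.\]
The Poincar\'e inequality now shows that $\|1-\sqrt\phi\|_2=o(1)$. Hence
\[\|\tau\|_2\le\|\tau\sqrt\phi\|_2+\Lambda\|1-\sqrt\phi\|_2=o(1),\]
and Theorem~\ref{core} applies for large index.\eproof

\subsection{Pluricanonical forms}

We now drop every assumption on $\na J$. Let $X$ be a compact Hermitian
$n$-manifold with $\diam=1$ and $|\sec|\le\eps$, where $\eps$ is small. Let $s$
be a non-zero holomorphic section of $K_X^m$ for some $m\ge1$, and let $Z$ be
its zero set. In the rest of \S5, the positive constants $c,C$ and those implied
by the symbol $O$ depend only on $n$. Constants that may also depend on $X$ and
$s$ carry the subscript $X$.

Near any point outside $Z$, choose a holomorphic $n$-form $\Om$ with $\Om^m=s$.
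It is closed, and $*\Om$ is a constant multiple of $\Om$. Thus $\Om$ is
harmonic, and the Weitzenb\"ock formula reads $\na^*\na\Om+\mathcal R\Om=0$ with
$|\mathcal R|\le C\eps$. The quantities
\[u=|\Om|^2,\qquad e=|\na\Om|^2,\qquad
S(Y,Y')=\re\la\na_Y\Om,\na_{Y'}\Om\ra-\tfrac12e\,g(Y,Y')\]
do not depend on the choice of root, and $u$ extends continuously by zero to
$Z$. The Weitzenb\"ock formula and the Ricci identity give
\begin{equation}\label{div}
\tfrac12\dv\na u=e+O(\eps u),\qquad\dv S=O(\eps\sqrt{ue})
\end{equation}
on $X\setminus Z$. The component of $\na_Y\Om$ of type $(n-1,1)$ has norm equal
to a fixed positive multiple of $|\Om||\na_YJ|$, so that
\begin{equation}\label{lower}e\ge c\,u\,\tau^2.\end{equation}

\begin{lemma}\label{ext} The function $e$ is integrable, $u$ lies in $W^{1,2}$,
and the equations (\ref{div}) hold on $X$ in the sense of distributions. In
particular, $\int e\le C\eps\int u$.\end{lemma}

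\bproof In local coordinates, write $s=h\,(dz^1\we\dots\we dz^n)^m$ and
$\gamma=dh/(mh)$. Then
\[\na\Om=\gamma\otimes\Om+O_X(|\Om|),\]
so $u+e$ is comparable to $u(1+|\gamma|^2)$. Outside $Z$, the function
$u|\gamma|^2$ is comparable to the Euclidean Laplacian of the subharmonic
function $|h|^{2/m}$, and is therefore locally integrable. Thus $e\in L^1$.
Since $|du|^2\le4ue$, the Lipschitz functions $\max(u-t,0)$ converge to $u$ in
$W^{1,2}$ as $t\to0$.

We also have
\begin{align*}
du&=2u\re\gamma+O_X(u),\\
S&=u\big(\re(\gamma\otimes\ol\gamma)-\tfrac12|\gamma|^2g\big)
+O_X\big(u(1+|\gamma|)\big).
\end{align*}
As $\gamma$ has type $(1,0)$, its real and imaginary parts are orthogonal and of
equal length. The leading term of $S$ therefore annihilates $\re\gamma$, and
\[|S(\na u,\cdot)|\le C_Xu^2(1+|\gamma|^2)\le C_Xu(u+e).\]

Let $\chi_t=\chi(u/t)$, where $\chi$ is smooth, vanishes on $[0,1]$, and equals
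1 on $[2,\infty)$. Multiply a test function or test vector field by $\chi_t$,
and integrate (\ref{div}) by parts on $X\setminus Z$. By the above bounds on
$|du|^2$ and $S(\na u,\cdot)$, the terms containing $d\chi_t$ are bounded by a
fixed multiple of the integral of $u+e$ over $\{t\le u\le2t\}$. This tends to
zero with $t$. For the last assertion, integrate the first equation over $X$.
\eproof

\subsection{The frequency function}

Lemma~\ref{ext} and (\ref{lower}) show that $\tau$ is small in a weighted mean.
We must rule out the possibility that it is large on a very small set.

Fix $x\in X$, and pull everything back by $\exp_x$ to the ball of radius 10 in
$T_xX$, on which $\exp_x$ is a local diffeomorphism. Let $r$ be the radial
function, and $B_r$ the closed ball of radius $r$. Integrals over balls and
spheres refer to the pulled-back metric, without normalization. By Hessian
comparison,
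\begin{equation}\label{hess}\na^2(r^2/2)=g+O(\eps r^2).\end{equation}

Let $N_r(y)$ be the number of preimages of $y\in X$ in $B_r$. Lifting a minimal
geodesic between $y$ and $y'$ shows that $N_1(y')\le N_2(y)\le N_3(y')$.
Integration over $y'$ gives $\vol B_1\le N_2(y)\vol X\le\vol B_3$. Hence, for
any function $\psi\ge0$ on $X$, however collapsed $X$ may be,
\begin{equation}\label{mean}
c\int\psi\le\int_{B_2}\psi\le C\int\psi,
\end{equation}
where $\int\psi$ continues to denote the mean over $X$.

For $0<r\le2$, define
\[\begin{aligned}
E(r)&=r^{2-2n}\int_{B_r}e,&\qquad I(r)&=r^{2-2n}\int_{\partial B_r}
\tfrac12\partial_ru,\\
V(r)&=r^{-2n}\int_{B_r}u,&H(r)&=r^{1-2n}\int_{\partial B_r}u.
\end{aligned}\]
By Lemma~\ref{ext}, $E$ and $H$ are locally absolutely continuous, and $I$ is
defined for almost every $r$.

\begin{lemma}\label{freq} We have $E(r)\le C\eps\,V(r)$ for all $x\in X$ and
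$0<r\le2$.\end{lemma}

\bproof The identities below hold for almost every $r$. The first equation of
(\ref{div}) gives
\begin{equation}\label{IE}I=E+O(\eps r^2V).\end{equation}
In particular, $\int_{\partial B_t}\partial_ru\ge-C\eps\int_{B_r}u$ for
$t\le r$. If we integrate the divergence of $u\,r\partial_r$ over $B_r$, and use
this inequality together with (\ref{hess}), we obtain
\begin{equation}\label{VH}V\le CH.\end{equation}
It follows that $H>0$. Again by (\ref{hess}),
\begin{equation}\label{Hp}H'=2I/r+O(\eps rH).\end{equation}

Next, integrate the divergence of $S(r\partial_r,\cdot)$ over $B_r$. The trace
of $S$ is $(1-n)e$, so (\ref{div}) and (\ref{hess}) give
\[r\int_{\partial B_r}\Big(|\na_{\partial_r}\Om|^2-\frac e2\Big)=
\big(1-n+O(\eps r^2)\big)\int_{B_r}e+O(\eps r)\int_{B_r}\sqrt{ue}.\]
The last integral is at most $r^{2n-1}\sqrt{VE}$. By (\ref{VH}) and the
Cauchy--Schwarz inequality on $\partial B_r$, we deduce that
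\[E'=2r^{2-2n}\int_{\partial B_r}|\na_{\partial_r}\Om|^2+O\big(\eps r(E+H)\big)
\ge\frac{2I^2}{rH}-C\eps r(E+H).\]
Combining this with (\ref{IE}), (\ref{VH}) and (\ref{Hp}),
\[\Big(\frac EH\Big)'\ge\frac{2I(I-E)}{rH^2}-C\eps r\Big(1+\frac EH\Big)
\ge-C\eps r\Big(1+\frac EH\Big).\]
Thus $(1+E/H)\exp(C\eps r^2)$ is non-decreasing.

By Lemma~\ref{ext}, (\ref{mean}) and (\ref{VH}), we have $E(2)\le C\eps H(2)$.
Therefore $E(r)\le C\eps H(r)$ for all $r\le2$. Now (\ref{Hp}) gives
$H'\le CH/r$, so that $H(t)\ge cH(r)$ for $r/2\le t\le r$. Hence $H\le CV$, and
the lemma follows.\eproof

\begin{proposition}\label{reg} For each $n$ and $\delta\in(0,1)$ there exists
$\eps>0$ such that every compact $\eps$-flat Hermitian $n$-manifold with
$\kappa\ge0$ satisfies $|\na J|\cdot\diam<\delta$.\end{proposition}

\bproof Normalize the diameter to be 1. Let $x$ be a point at which $\tau$
attains its maximum $T$, and suppose that $T\ge\delta$. Put $\lambda=\max(1,T)$,
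and multiply the pulled-back metric on the ball in $T_xX$ by $\lambda^2$. For
the new metric $|\sec|\le1$ and $|\na J|\le1$, and the injectivity radius is
bounded below near the origin. On a ball of definite size there are thus
harmonic coordinates in which the metric is uniformly equivalent to the
Euclidean one and uniformly bounded in $C^{1,1/2}$ \cite{JK}. In these
coordinates, $J$ is uniformly bounded in $C^1$.

Integrability of the orthogonal structure $J$ is expressed by the equations
$\na_{JY}J=J\na_YJ$. We regard these as a linear first-order system for the
matrix $J$, whose coefficients and inhomogeneous term are bounded in
$C^{0,1/2}$. Its symbol at a real covector $\zeta\ne0$ sends a matrix $W$ to
\[Y\longmapsto\zeta(JY)\,W-\zeta(Y)\,JW.\]
This is injective, as one sees by choosing $Y$ with $\zeta(Y)=0$ and
$\zeta(JY)\ne0$. Interior Schauder estimates therefore bound $J$ in $C^{1,1/2}$
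on a smaller ball, and hence bound $|\na J|$ in $C^{0,1/2}$.

In the rescaled metric, $|\na J|$ takes the value $T/\lambda\ge\delta$ at the
origin. Returning to the original metric, we conclude that $\tau\ge T/2$ on
$B_r$, where $r=c\,\delta^2/\lambda\le2$. By (\ref{lower}),
\[E(r)\ge c\,r^2T^2\,V(r)\ge c\,\delta^6\,V(r).\]
Since $V(r)>0$, this contradicts Lemma~\ref{freq} if $\eps$ is small enough.
\eproof

We can now complete the proof of the first theorem of the Introduction.

\begin{theorem}\label{main} For each $n$ there exists $\eps(n)>0$ such that
every compact $\eps(n)$-flat Hermitian $n$-manifold $X$ with $\kappa(X)\ge0$ is
a complex infra-nilmanifold. If $\pi_1(X)$ is nilpotent, then $X$ is a complex
nilmanifold.\end{theorem}

\bproof Normalize the diameter to be 1. For $\eps(n)$ small enough, $X$ has a
finite cover diffeomorphic to a nilmanifold \cite{Gro}, and so is aspherical. By
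Proposition~\ref{reg}, we may also choose $\eps(n)$ so that $X$ satisfies the
inequalities of Theorem~\ref{core} with $\Lambda=1$.\eproof

\section{Applications}

Call two compact complex manifolds \emph{commensurable} if they have a common
finite unramified cover. Theorem~\ref{main} and Example~\ref{dense} together
describe complex nilmanifolds without reference to Lie groups.

\begin{corollary} A compact complex $n$-manifold is commensurable with a complex
nilmanifold if and only if it is commensurable with an $\eps(n)$-flat Hermitian
manifold of non-negative Kodaira dimension.\end{corollary}

Since a lattice determines the ambient nilpotent group \cite{Mal}, we also
obtain a statement about all complex structures on a given nilmanifold.

\begin{corollary}\label{fixed} Let $X$ be a compact complex $n$-manifold with
$\kappa(X)\ge0$ that is homotopy equivalent to a nilmanifold $\Ga\bs G$. If $X$
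has an $\eps(n)$-flat Hermitian metric, then it is biholomorphic to $\Ga\bs G$
with an invariant complex structure. When $G$ is abelian, $X$ is a complex torus
if and only if it has such a metric.\end{corollary}

The invariant complex structures on $G$ form a real algebraic set, so the
manifolds in Corollary~\ref{fixed} that admit such a metric fall into finitely
many deformation classes. There are none at all if $\g$ has no complex
structure, as happens for 16 of the 34 nilpotent Lie algebras of dimension 6
\cite{Sal}.

The abelian structures studied in \cite{MPPS} appear as an extremal case.

\begin{corollary} A compact complex $n$-manifold $X$ is a nilmanifold with an
abelian complex structure if and only if $\kappa(X)\ge0$, $h^{0,1}(X)\ge n$, and
$X$ has an $\eps(n)$-flat Hermitian metric.\end{corollary}

\bproof Let $X$ be a complex infra-nilmanifold. By \cite[Theorem 1.1]{HST},
invariant forms compute the Dolbeault cohomology of any complex nilmanifold.
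Hence $H^{0,1}(X)$ is the space of $\dbar$-closed invariant $(0,1)$-forms on $G$
that are fixed by the affine deck transformations. This has dimension at most
$n$. Equality holds exactly when $\fq$ is abelian and every deck transformation
is a left translation. Now apply Theorem~\ref{main} and Example~\ref{nilp}.
\eproof

\subsection{Final examples}

\begin{exa} Let $J_0$ be a nilpotent complex structure on $\Ga\bs G$. By
Example~\ref{nilp}, it has a Hermitian metric $g_0$ for which the inequalities
of Theorem~\ref{core} are strict. If a complex structure $J$ is $C^2$-close to
$J_0$, they persist for the average of $g_0$ and $g_0(J\cdot,J\cdot)$, rescaled
to have diameter 1. Thus $J$ is equivalent to an invariant structure. This
recovers the invariance theorems of \cite{MPPS,CFP} without Kuranishi's
construction.\end{exa}

\begin{exa}\label{bl} Identify $\bC P^1$ with the space of orthogonal complex
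structures on $\R^4$ inducing a given orientation. Let $\Sigma$ be an elliptic
curve, and $j\colon\Sigma\to\bC P^1$ a non-constant holomorphic map. Giving the
fibre over $z$ the structure $j(z)$ defines a complex structure on
$\Sigma\times T^4$ that is orthogonal for the flat product metric
\cite{Bla,BSV}. Its canonical bundle is the pull-back of a negative line bundle
on $\Sigma$, so it is not a complex infra-nilmanifold.\end{exa}

We end with three comments on the hypotheses.

\begin{enumerate}

\item Example~\ref{bl} shows that the conditions on $K_X$ cannot be omitted from
Theorems~\ref{ricci} and \ref{main}, even for flat metrics. As the degree of $j$
is arbitrary, curvature and diameter alone do not bound $\na J$.

\item Asphericity cannot be omitted from Theorems~\ref{core} and \ref{ricci}, as
is shown by a K3 surface with a Ricci-flat K\"ahler metric.

\item We do not know whether the constant in Theorem~\ref{ricci} can be chosen
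independently of $\Lambda$.

\end{enumerate}

It remains to describe the $\eps(n)$-flat Hermitian manifolds with
$\kappa=-\infty$. Example~\ref{bl} suggests asking whether each of them is
finitely covered by a holomorphic family of complex nilmanifolds over an abelian
variety.

\begin{thebibliography}{99}\small\setlength{\itemsep}{0pt}

\bibitem{Alm} F.J.~Almgren, {\it Almgren's Big Regularity Paper}, World
Scientific, 2000.

\bibitem{ACGR} E.~Aubry, B.~Colbois, P.~Ghanaat, E.A.~Ruh, Curvature, Harnack's
inequality, and a spectral characterization of nilmanifolds, Ann.\ Global Anal.\
Geom.\ 23 (2003).

\bibitem{BDV} M.L.~Barberis, I.G.~Dotti, M.~Verbitsky, Canonical bundles of
complex nilmanifolds, with applications to hypercomplex geometry, Math.\ Res.\
Lett.\ 16 (2009).

\bibitem{Bla} A.~Blanchard, Recherche de structures analytiques complexes sur
certaines vari\'et\'es, C.~R.\ Acad.\ Sci.\ Paris 236 (1953).

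\bibitem{BSV} L.~Borisov, S.~Salamon, J.~Viaclovsky, Twistor geometry and warped
product orthogonal complex structures, Duke Math.\ J.\ 156 (2011).

\bibitem{Cat} F.~Catanese, Deformation in the large of some complex manifolds,
I, Ann.\ Mat.\ Pura Appl.\ 183 (2004).

\bibitem{COP} F.~Catanese, K.~Oguiso, T.~Peternell, On volume preserving complex
structures on real tori, Kyoto J.\ Math.\ 50 (2010).

\bibitem{Col} T.H.~Colding, Ricci curvature and volume convergence, Ann.\ of
Math.\ 145 (1997).

\bibitem{CFP} S.~Console, A.~Fino, Y.S.~Poon, Stability of abelian complex
structures, Internat.\ J.\ Math.\ 17 (2006).

\bibitem{CFGU} L.A.~Cordero, M.~Fern\'andez, A.~Gray, L.~Ugarte, Compact
nilmanifolds with nilpotent complex structures: Dolbeault cohomology, Trans.\
Amer.\ Math.\ Soc.\ 352 (2000).

\bibitem{Gal} S.~Gallot, Isoperimetric inequalities based on integral norms of
Ricci curvature, Ast\'erisque 157--158 (1988).

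\bibitem{GL} N.~Garofalo, F.-H.~Lin, Monotonicity properties of variational
integrals, $A_p$ weights and unique continuation, Indiana Univ.\ Math.\ J.\ 35
(1986).

\bibitem{Gau} P.~Gauduchon, La 1-forme de torsion d'une vari\'et\'e hermitienne
compacte, Math.\ Ann.\ 267 (1984).

\bibitem{Gro} M.~Gromov, Almost flat manifolds, J.\ Differential Geom.\ 13
(1978).

\bibitem{HRSTW} K.~Hasegawa, S.~Rollenske, L.~Sillari, A.~Tomassini, K.~Wehler,
Biholomorphism type of left-invariant complex structures on nilpotent Lie
groups, arXiv:2606.31448.

\bibitem{HST} K.~Hasegawa, L.~Sillari, A.~Tomassini, Invariant forms compute the
Dolbeault cohomology of complex nilmanifolds, arXiv:2607.26786.

\bibitem{JK} J.~Jost, H.~Karcher, Geometrische Methoden zur Gewinnung von
a-priori-Schranken f\"ur harmonische Abbildungen, Manuscripta Math.\ 40 (1982).

\bibitem{KW} V.~Kapovitch, B.~Wilking, Structure of fundamental groups of
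manifolds with Ricci curvature bounded below, arXiv:1105.5955.

\bibitem{KYZ} G.~Khan, B.~Yang, F.~Zheng, The set of all orthogonal complex
structures on the flat 6-tori, Adv.\ Math.\ 319 (2017).

\bibitem{Mal} A.I.~Malcev, On a class of homogeneous spaces, Amer.\ Math.\ Soc.\
Transl.\ 39 (1951).

\bibitem{MPPS} C.~McLaughlin, H.~Pedersen, Y.S.~Poon, S.~Salamon, Deformation of
2-step nilmanifolds with abelian complex structures, J.\ London Math.\ Soc.\ 73
(2006).

\bibitem{Rol1} S.~Rollenske, Lie-algebra Dolbeault cohomology and small
deformations of nilmanifolds, J.\ London Math.\ Soc.\ 79 (2009).

\bibitem{Rol2} S.~Rollenske, Geometry of nilmanifolds with left-invariant
complex structure and deformations in the large, Proc.\ London Math.\ Soc.\ 99
(2009).

\bibitem{Ruh} E.A.~Ruh, Almost flat manifolds, J.\ Differential Geom.\ 17
(1982).

\bibitem{Sal} S.~Salamon, Complex structures on nilpotent Lie algebras, J.\ Pure
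Appl.\ Algebra 157 (2001).

\bibitem{Som} A.J.~Sommese, Quaternionic manifolds, Math.\ Ann.\ 212 (1975).

\bibitem{Tau} C.H.~Taubes, The zero loci of $\mathbb Z/2$ harmonic spinors in
dimension 2, 3 and 4, arXiv:1407.6206.

\bibitem{WYZ} Q.~Wang, S.-T.~Yau, F.~Zheng, Orthogonal complex structures on
flat tori, arXiv:2609.08238.

\end{thebibliography}

\end{document}
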